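\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=29mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\norm}[1]{\lVert #1\rVert}

\title{The group of area-preserving homeomorphisms\\ of the sphere is not generated by flows}
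\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the group of area-preserving homeomorphisms of the two-sphere is not generated by its one-parameter subgroups, and that the same holds for the disk. A generic element is not a finite product of flows, even if finite energy homeomorphisms are allowed as extra factors. The obstruction is a sequence of continuous quasimorphisms which vanish on every flow and detect braiding in smaller and smaller disks. We obtain them by adding a function of the braid type to the action functional of Lagrangian Floer theory in symmetric products.
\end{abstract}

\tableofcontents

\section{Introduction and main results}
\subsection{Flows and the main results}

Let $\omega$ be an area form on $S^2$ with $\int\omega=1$. Denote by $\G$ the group of homeomorphisms of $S^2$ which preserve orientation and area, with the uniform topology. It contains the Hamiltonian group $\Ham(S^2)$ as a dense subgroup \cite{Oh06,Sik07}. On $\Ham(S^2)$ we have the Hofer norm
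\[
\norm{\phi}_{\rm H}=\inf_{\phi^1_H=\phi}\int_0^1(\max H_t-\min H_t)\,dt
\]
and the associated bi-invariant metric $d_{\rm H}$. An element of $\G$ has \emph{finite energy} if it is a uniform limit of Hamiltonian diffeomorphisms with bounded Hofer norms.

A \emph{flow} is a continuous homomorphism $t\mapsto f^t$ from $\R$ to $\G$. We use the same word for its time-one map. No regularity is assumed, so the fixed set may be wild and an orbit may have positive area.

The flows generate a dense normal subgroup of $\G$. In the smooth setting, and for volume-preserving homeomorphisms of higher-dimensional spheres, the corresponding subgroup is the whole identity component, because that component is simple. The group $\G$ is not simple, but the maps used to prove this are themselves flows. This leaves the question of whether flows generate $\G$. We show that they do not.

\begin{theorem}\label{thm:main}
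The group $\G$ is not generated by flows. In fact, every open disk in $S^2$ supports an element of $\G$ which is not a finite product of flows and finite energy homeomorphisms.
\end{theorem}

The products of flows form a small subgroup, both algebraically and topologically.

\begin{theorem}\label{thm:hom}
For every open disk $V\subset S^2$ there is a homomorphism
\[
\Psi:\G\longrightarrow\R^{\mathbb N}/\ell^\infty
\]
which is surjective on the elements supported in $V$. Its kernel is meagre and contains all flows and all finite energy homeomorphisms.
\end{theorem}

Both results come from the next one. A \emph{quasimorphism} is a real function $\psi$ on a group whose \emph{defect} $\sup|\psi(fg)-\psi(f)-\psi(g)|$ is finite. It is \emph{homogeneous} if $\psi(f^n)=n\psi(f)$ for all $n\in\mathbb Z$. A homogeneous quasimorphism is conjugation invariant, and additive on commuting elements.

\begin{theorem}\label{thm:qm}
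For every even $k\ge6$ there is a continuous homogeneous quasimorphism $\psi_k:\G\to\R$ with the following properties.
\begin{enumerate}
\item[(a)] $|\psi_k(sf)-\psi_k(f)|\le k\norm{s}_{\rm H}$ for $s\in\Ham(S^2)$ and $f\in\G$.
\item[(b)] $\psi_k$ vanishes on elements supported in a smooth disk of area at most $1/(k+1)$.
\item[(c)] Every smooth open disk of area at least $4/k$ supports a Hamiltonian diffeomorphism $g$ with $\psi_k(g)\ne0$.
\item[(d)] $\psi_k$ vanishes on every flow.
\end{enumerate}
\end{theorem}

\paragraph{Historical and bibliographical comments:}
The simplicity theorems mentioned above are due to Banyaga \cite{Ban78} and Fathi \cite{Fat80}. Fathi's method leaves out dimension two. There, Cristofaro-Gardiner, Humili\`ere and Seyfaddini showed that the finite energy homeomorphisms form a proper normal subgroup, for the disk \cite{CHS24a} and for the sphere \cite{CHS24b}. The normal subgroups were studied further by Polterovich--Shelukhin \cite{PS23} and by Cristofaro-Gardiner--Humili\`ere--Mak--Seyfaddini--Smith \cite{CHMSS22}, using spectral invariants of Lagrangian links. The infinite energy maps in these works are infinite twists, which are flows. We know of no earlier answer to the generation question.

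Quasimorphisms vanishing on smooth autonomous maps were found by Brandenbursky--K\k{e}dra \cite{BK13}, using the braid averages of Gambaudo--Ghys \cite{GG04}; see also \cite{BM19}. In genus zero this construction does not give continuity in the uniform topology. Jia--Webb \cite{JW25} constructed continuous quasimorphisms on $\G$ from actions on curve graphs, but theirs vanish on all maps supported in small disks. For our purpose continuity, (c) and (d) must hold together.

The idea that makes this possible comes from the recent solution of the equator conjecture by Polterovich and Shelukhin \cite{PS26}. Their Strip Lemma rests on the observation that, in a symmetric product of the sphere, each intersection of a Floer strip with the diagonal costs a fixed amount of action and changes a braid by one half twist. They apply it to one selected strip. We apply it to all the curves counted by the theory, including the triangles defining the product, and obtain a new filtration of the Floer complex.

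Several other ingredients are borrowed. The Floer theory is that of \cite{CHMSS22}. The passage from spectral numbers to quasimorphisms follows Entov--Polterovich \cite{EP03}, in a Lagrangian form close to \cite{LZ18,KS21}. Continuity comes from a criterion of Entov--Polterovich--Py \cite{EPP12}. Assembling a sequence of quasimorphisms into a homomorphism follows \cite{CHMSS22,PS23}. The relocation of supports in Section~\ref{sec:end} is Sikorav's trick \cite{Sik90}.

\paragraph{Organization of the paper:}
Section~\ref{sec:red} contains the reductions
\[
\text{Theorem~\ref{thm:qm}}\ \Longrightarrow\ \text{Theorem~\ref{thm:hom}}\ \Longrightarrow\ \text{Theorem~\ref{thm:main}}.
\]
Section~\ref{sec:floer} states what we need from Floer theory. In Section~\ref{sec:twist} we turn a quasimorphism on a mapping class group into one on $\G$. In Section~\ref{sec:start} we choose the former and prove (a)--(c). Property (d) is proved in Section~\ref{sec:flows}, and Section~\ref{sec:misc} gives two further consequences.

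\section{Reductions}\label{sec:red}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:hom}]
Take any element supported in the given disk on which $\Psi$ is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom} assuming Theorem~\ref{thm:qm}]
Put $V_0=V$. Choose inductively smooth open disks $U_j,V_j$ with disjoint closures contained in $V_{j-1}$, and even integers $k_j\ge6$, such that
\[
\area U_j\ge\frac4{k_j},\qquad \area V_j\le\frac1{k_j+1},\qquad \diam V_j\le\frac1j .
\]
At each step we pick $U_j$ first, then $k_j$, then $V_j$. By (c) there is $g_j$ supported in $U_j$ with $\psi_{k_j}(g_j)\ne0$. Let $M_j$ be the largest of $k_j$, $|\psi_{k_j}(g_j)|$ and the defect of $\psi_{k_j}$. Then
\[
\Psi(f)=\bigl[(\psi_{k_j}(f)/M_j)_{j\ge1}\bigr]
\]
is a homomorphism. It vanishes on flows by (d). If $f$ is a limit of maps of Hofer norm at most $E$, then (a) and continuity give $|\psi_{k_j}(f)|\le k_jE$, so $\Psi(f)=0$.

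For any integers $n_j$ the product $g=\prod_jg_j^{n_j}$ belongs to $\G$, because the supports are disjoint and shrink to a point. The product of the factors with index greater than $j$ is supported in $V_j$. By (b) and additivity on commuting elements,
\[
\psi_{k_j}(g)=\sum_{i\le j}n_i\psi_{k_j}(g_i).
\]
Given a real sequence $(t_j)$, we can therefore choose the $n_j$ one after another so that $|\psi_{k_j}(g)/M_j-t_j|\le1$. This proves surjectivity.

The kernel is the union over $m\in\mathbb N$ of the closed sets $\{f:|\psi_{k_j}(f)|\le mM_j\text{ for all }j\}$. If one of them had an interior point, the kernel would be an open subgroup. But the tails $\prod_{i>j}g_i^{n_i}$ converge to the identity, and all have the same image $\Psi(g)$, which can be nonzero. So the kernel is meagre.
\end{proof}

\section{Input from Floer theory}\label{sec:floer}

Fix an even $k\ge6$ and disjoint smooth closed disks $D_1,\dots,D_k\subset S^2$ of the same area $a$, where
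\[
\frac1{k+1}<a<\frac1k,\qquad\text{and put}\quad \eta=\frac{(k+1)a-1}{2(k-1)}>0 .
\]
Let $X=\Sym^k(S^2)\cong\mathbb{CP}^k$, let $\Delta\subset X$ be the hypersurface of configurations with a repeated point, and let $Y=X\setminus\Delta$. The configurations with one point on each circle $\partial D_i$ form a Lagrangian torus $T\subset Y$. We use the Floer theory of $T$ constructed in \cite[\S\S4--6]{CHMSS22}, with the conventions of \cite[\S3]{PS26} and with all counts reduced modulo two.

\subsection{The complex and its operations}

Given a Hamiltonian $H$ on $S^2$, take a cutoff $\chi:X\to[0,1]$ which vanishes near $\Delta$ and equals one near $\bigcup_t\phi^t_H(T)$. Put
\[
K_t(x)=\chi(x)\sum_{p\in x}H_t(p)+(1-\chi(x))\,k\int_{S^2}H_t\,\omega .
\]
The symplectic form $\omega_X$ is induced from the product and smoothed inside the region where $\chi=0$. In that region all almost complex structures are the integrable one and all Hamiltonian vector fields vanish.

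A \emph{chord} is a path $x(t)=\phi_H^t(x(0))$ with both endpoints on $T$. A \emph{cap} $\widehat x$ is a homotopy, with endpoints on $T$, from a fixed constant path to the chord. Its action is
\[
\A(\widehat x)=\int_0^1K_t(x(t))\,dt-\omega_X(\widehat x)-\eta\,(\widehat x\cdot\Delta),
\]
and caps of a chord with the same action are identified. Since $(1-ka)+2\eta(k-1)=a$, every disk class $d$ with boundary on $T$ satisfies
\[
\omega_X(d)+\eta(d\cdot\Delta)=\tfrac a2\,\mu(d),
\]
where $\mu$ is the Maslov index \cite[Lemma~4.21]{CHMSS22}. Holomorphic disks and spheres meet $\Delta$ nonnegatively. So the nonconstant ones have positive index, and index bounds give area bounds. The theory is therefore that of a monotone Lagrangian \cite{BC09,LZ18}. We use the following five facts.

\begin{enumerate}
\item[(F1)] Call $H$ nondegenerate if $\phi_H^1(T)$ is transverse to $T$. Then the capped chords are a basis of a $\mathbb Z$-graded complex $CF(H)$ over $\F_2$, finite-dimensional in each degree, whose differential counts Floer strips. Recapping defines an automorphism $\zeta$ which lowers degree by $2$ and action by $a$.

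\item[(F2)] Continuation maps, which also count strips, identify the homologies of all these complexes with one graded space $A$.

\item[(F3)] Let $H,H'$ vanish near $t=0,1$, and write $H*H'$ for their concatenation. Counting Floer triangles gives a chain map $CF(H)\otimes CF(H')\to CF(H*H')$ of degree $-k$. It induces an associative product on $A$, independent of $H,H'$, with a unit $\one$ of degree $k$. As the domain of a triangle one can take $\R\times[0,2]$ slit along $(-\infty,0]\times\{1\}$, with the Floer equation of the concatenated Hamiltonian.

\item[(F4)] Put $\overline H_t=-H_{1-t}$. Reversing chords, caps and strips identifies $CF_j(\overline H)$ with the dual of $CF_{k-j}(H)$. It changes the sign of the action.

\item[(F5)] There are $e_1,\dots,e_k\in A$ of degree $k-1$ whose ordered monomials $e_{i_1}\cdots e_{i_m}$, with $i_1<\dots<i_m$ and $0\le m\le k$, form a basis of $A$ over $\F_2[\zeta^{\pm1}]$. They satisfy
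\begin{equation}\label{eq:clifford}
e_ie_j+e_je_i=\zeta\one\qquad(i\ne j).
\end{equation}
\end{enumerate}

Here is where (F5) comes from. By \cite[Theorem~5.11]{CHMSS22} the disk potential of $T$ is $z_1+\dots+z_k+(z_1\cdots z_k)^{-1}$. In other words, the Maslov index two disks through a generic point of $T$ contribute the boundary classes $\ell_1,\dots,\ell_k$ and $-\sum\ell_i$, once each, where the $\ell_i$ are the coordinate circles. These classes add up to zero. Hence $A\cong H_*(T;\F_2)\otimes\F_2[\zeta^{\pm1}]$, and the product deforms the intersection product. For $e,e'\in H_{k-1}(T)$, the anticommutator is $\zeta\one$ times the sum of $(e\cdot\partial d)(e'\cdot\partial d)$ over these disks $d$; see \cite{Cho05,BC12}. Taking the $e_i$ dual to the $\ell_i$ gives \eqref{eq:clifford}.

\subsection{Key observation: the diagonal term for strips and triangles}

For strips, the next lemma is the estimate behind the Strip Lemma \cite[\S3.3]{PS26}.

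\begin{lemma}\label{lem:diag}
Let $u$ be a curve counted by a differential, a continuation map or a product, and let $r=u\cdot\Delta$. Then $u$ meets $\Delta$ in finitely many points, all with positive multiplicity, and
\begin{equation}\label{eq:diag}
\A(\text{output})\le\sum\A(\text{inputs})+\kappa-\eta r .
\end{equation}
For a differential, $\kappa=0$. For a product, $\kappa$ can be made arbitrarily small. For continuation from $K$ to $K'$, it can be made arbitrarily close to $\int_0^1\max(K'_t-K_t)\,dt$.
\end{lemma}

\begin{proof}
The boundary and the asymptotic chords of $u$ avoid $\Delta$, and $u$ is holomorphic near $\Delta$. This gives the first assertion. The output cap is obtained by gluing $u$ to the input caps, so Stokes' formula gives
\[
\A(\text{output})-\sum\A(\text{inputs})=-E(u)+\int(\partial_sK)(u)\,ds\,dt-\eta r ,
\]
where $E(u)\ge0$ is the energy. The integral vanishes for differentials and for the slit model of the product. For a monotone linear interpolation from $K$ to $K'$ it is at most $\int\max(K'_t-K_t)\,dt$. The perturbations needed for transversality are supported away from $\Delta$ and add an arbitrarily small error.
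\end{proof}

If $K,K'$ are made from $H,H'$ with a common cutoff, then
\begin{equation}\label{eq:cutoff}
\max(K'_t-K_t)\le k\max(H'_t-H_t).
\end{equation}

\section{Braids, half twists, and the twisted action}\label{sec:twist}

\subsection{Labels}

Fix $P\in T$, and let $\Gamma=\Mod(S^2,P)$ be the group of orientation-preserving mapping classes which preserve the set $P$. For $x\in T$, move $P$ to $x$ along a path in $T$ and extend this motion to an ambient isotopy with endpoint $\theta_x$. Each coordinate circle of $T$ contracts in $Y$ across the corresponding disk $D_i$. Hence the isotopy class of $\theta_x:(S^2,P)\to(S^2,x)$ does not depend on the path.

If $f\in\G$ and both $x$ and $f(x)$ lie in $T$, define the \emph{label}
\[
\beta(f,x)=[\theta_{f(x)}^{-1}\circ f\circ\theta_x]\in\Gamma .
\]
It is locally constant in the pair $(f,x)$. Let $\mathcal B(f)$ be the set of all labels of $f$. By compactness of $T$ this set is finite, and
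\begin{equation}\label{eq:semi}
\mathcal B(f')\subset\mathcal B(f)\qquad\text{for all $f'$ sufficiently close to $f$.}
\end{equation}

The label of a chord $x$ is $\beta_x=\beta(\phi_H^1,x(0))$. Equivalently, close the chord by paths in $T$ to a loop in $Y$, and apply the evaluation antihomomorphism $\pi_1(Y,P)\to\Gamma$. Reversing a chord inverts its label.

Call a homogeneous quasimorphism $Q:\Gamma\to\R$ \emph{admissible} if it vanishes on half twists and has defect at most $\eta$. The zero function is admissible.

\begin{lemma}\label{lem:braid}
Let $Q$ be admissible, and let $u$ and $r$ be as in Lemma~\ref{lem:diag}. Then
\[
\Bigl|Q(\beta_{\rm output})-\sum Q(\beta_{\rm input})\Bigr|\le
\begin{cases}\eta r&\text{for a strip,}\\ \eta(r+1)&\text{for a triangle.}\end{cases}
\]
\end{lemma}

\begin{proof}
We argue as in \cite[Lemma~4.1]{PS26}. Perturb $u$ near its intersections with $\Delta$ so that it meets the smooth part of $\Delta$ transversely in exactly $r$ points. The domain is a disk, so its boundary loop is a product of $r$ meridians of $\Delta$. These evaluate to half twists. Thus the output label is obtained from the input label, or from the product of the two input labels, by multiplying by $r$ half twists or their inverses. Each multiplication changes $Q$ by at most $\eta$. For a triangle, splitting the product of the two inputs costs a further $\eta$.
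\end{proof}

\subsection{Twisted spectral numbers}

For admissible $Q$ define the \emph{twisted action}
\[
\A_Q(\widehat x)=\A(\widehat x)+Q(\beta_x).
\]
When the two lemmas are added, the terms $\eta r$ cancel. So the differential does not increase $\A_Q$, a continuation map increases it by at most $\kappa$, and the product increases it by at most $\kappa+\eta$.

For nondegenerate $H$ and a nonzero homogeneous $b\in A$, put
\[
c_Q(b,H)=\min_{[\xi]=b}\ \max_{\widehat x\in\xi}\A_Q(\widehat x)+\frac a2(k-\deg b).
\]
The minimum runs over cycles of the same degree as $b$. The last term ensures that $c_Q(\zeta b,H)=c_Q(b,H)$. We set $c_Q(0,H)=-\infty$. For $b,b'$ of equal degree,
\[
c_Q(b+b',H)\le\max\{c_Q(b,H),c_Q(b',H)\}.
\]

\begin{lemma}\label{lem:spec}
The number $c_Q(b,H)$ does not depend on the auxiliary choices, and is unchanged by time reparametrization. It extends continuously to all Hamiltonians, and
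\begin{gather}
k\int_0^1\min(H'_t-H_t)\,dt\le c_Q(b,H')-c_Q(b,H)\le k\int_0^1\max(H'_t-H_t)\,dt,\label{eq:lip}\\
c_Q(bb',H*H')\le c_Q(b,H)+c_Q(b',H')+\eta .\label{eq:tri}
\end{gather}
\end{lemma}

\begin{proof}
Changing the almost complex structures gives continuation maps in both directions with $\kappa$ arbitrarily small. Changing the smoothing of the symplectic form, inside the region where $K$ is spatially constant and the complex structure is fixed, changes neither the curves nor the actions.

Two cutoffs, or two time parametrizations, are joined by linear interpolation. Along it the chords, their labels and their actions stay the same. So $c_Q(b,H)$ stays in a fixed finite set. It varies continuously by the estimate for continuation maps, and is therefore constant.

The same estimate, with \eqref{eq:cutoff}, gives \eqref{eq:lip} and hence the extension to degenerate Hamiltonians. The estimate for the product gives \eqref{eq:tri} when $H$, $H'$ and $H*H'$ are nondegenerate, and the general case follows by continuity. For arbitrary $H,H'$, the concatenation is formed after reparametrizing time.
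\end{proof}

Write $c_Q(H)=c_Q(\one,H)$. For the rest of this section, $O(1)$ denotes a quantity bounded in terms of $k$, $a$ and $Q$ only.

\begin{proposition}\label{prop:quasi}
For all Hamiltonians $H,H'$,
\[
c_Q(H)+c_Q(\overline H)=O(1),\qquad c_Q(H*H')=c_Q(H)+c_Q(H')+O(1).
\]
\end{proposition}

\begin{proof}
We first show that
\begin{equation}\label{eq:compare}
c_Q(b,H)=c_Q(H)+O(1)\qquad\text{for every nonzero homogeneous }b\in A .
\end{equation}
By \eqref{eq:tri}, $c_Q(b,H)\le c_Q(H)+c_Q(b,0)+\eta$. Up to powers of $\zeta$ there are only finitely many homogeneous classes, so this gives the upper bound.

For the lower bound put $e_i'=\sum_{j\ne i}e_j$ and $\partial_ib=e_i'b+be_i'$. Each $\partial_i$ is a derivation of $A$. Since $k$ is even, \eqref{eq:clifford} gives
\[
\partial_ie_i=(k-1)\zeta\one=\zeta\one,\qquad \partial_ie_l=(k-2)\zeta\one=0\quad(l\ne i).
\]
Among the ordered monomials occurring in $b$, choose one whose index set $I$ is maximal under inclusion. Applying $\partial_i$ for all $i\in I$ turns $b$ into $\zeta^m\one$ for some $m$. By \eqref{eq:tri}, each of these at most $k$ steps raises $c_Q(\cdot,H)$ by at most $c_Q(e_i',0)+\eta$. This proves \eqref{eq:compare}.

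Now let $H$ be nondegenerate. Since $Q(\beta^{-1})=-Q(\beta)$, the duality (F4) changes the sign of $\A_Q$. In a filtered complex of finite-dimensional spaces, the level of a nonzero class is minus the least level of a dual class which pairs nontrivially with it. Hence there is a nonzero $b\in A$ of degree $0$ with
\[
c_Q(\one,H)+c_Q(b,\overline H)=ak/2 .
\]
Together with \eqref{eq:compare}, this proves the first assertion. It extends to degenerate $H$ by continuity.

The upper bound in the second assertion is \eqref{eq:tri}. For the lower bound, apply \eqref{eq:tri} to $\overline{H'}*\overline H=\overline{H*H'}$ and use the first assertion three times.
\end{proof}

\subsection{Passing to homeomorphisms}

We use the following result of \cite{EPP12}. \emph{Suppose that a homogeneous quasimorphism on $\Ham(S^2)$ is linear on one-parameter subgroups and vanishes on all maps supported in disks of area less than some fixed positive number. Then it is continuous in the uniform topology, and extends to a continuous homogeneous quasimorphism on $\G$.}

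\begin{proposition}\label{prop:psi}
For every admissible $Q$ there is a continuous homogeneous quasimorphism $\psi:\G\to\R$ which has properties {\rm(a)} and {\rm(b)} of Theorem~\ref{thm:qm} and satisfies
\begin{equation}\label{eq:pinch}
\min_{\mathcal B(f)}Q-C\le\psi(f)\le\max_{\mathcal B(f)}Q+C\qquad(f\in\G)
\end{equation}
for a constant $C$ independent of $f$.
\end{proposition}

\begin{proof}
Put $\Theta(H)=c_Q(H)-c_0(H)$. For nondegenerate $H$ the two terms come from two filtrations of the same complex, which differ on each generator by the value of $Q$ on its label. Thus
\begin{equation}\label{eq:theta}
\min_{\mathcal B(\phi_H^1)}Q\le\Theta(H)\le\max_{\mathcal B(\phi_H^1)}Q .
\end{equation}
By \eqref{eq:semi} and \eqref{eq:lip} this holds for all $H$. Note that $\mathcal B(f)$ is never empty, by \eqref{eq:semi} and because $A\ne0$.

In particular $\Theta(H)=0$ whenever $\phi_H^1=\id$. If $H$ and $H'$ have the same time-one map, apply this to $H*\overline{H'}$. Proposition~\ref{prop:quasi}, used for $Q$ and for $0$, gives $\Theta(H)=\Theta(H')+O(1)$. So, up to a bounded error, $\Theta$ is a function on $\Ham(S^2)$, and by the same proposition it is a quasimorphism. Let $\psi$ be its homogenization. Then $\psi(\phi_H^1)=\Theta(H)+O(1)$, and \eqref{eq:pinch} holds on $\Ham(S^2)$.

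By \eqref{eq:lip}, $|\Theta(H)|\le k\int(\max H_t-\min H_t)\,dt$. Applying this to repeated concatenations gives $|\psi(\phi)|\le k\norm{\phi}_{\rm H}$. For $s,\phi\in\Ham(S^2)$, the map $(s\phi)^n\phi^{-n}$ is a product of $n$ conjugates of $s$. Hence
\[
n\,|\psi(s\phi)-\psi(\phi)|\le kn\norm{s}_{\rm H}+O(1),
\]
which proves (a) on $\Ham(S^2)$. It follows that $\psi$ is linear on one-parameter subgroups.

A map supported in a smooth disk of area less than $a$ is conjugate to one supported in the interior of $D_1$. All powers of the latter have only the trivial label. By \eqref{eq:pinch} and homogeneity, $\psi$ vanishes on it. The criterion above now applies, and $\psi$ extends continuously to $\G$.

Property (a) extends by density, and \eqref{eq:pinch} extends by density and \eqref{eq:semi}. The argument of the previous paragraph then gives (b) for homeomorphisms.
\end{proof}

\section{Starting the construction}\label{sec:start}

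\subsection{A quasimorphism on the mapping class group}

Fix a four-point set $I_0\subset S^2$. There is a nonzero homogeneous quasimorphism
\[
\varrho:\Mod(S^2,I_0)\longrightarrow\R
\]
which vanishes on the stabilizer of every curve separating $I_0$ into two pairs. Indeed, this group maps onto $\mathrm{PSL}(2,\mathbb Z)$, and those stabilizers map to parabolic or trivial elements. One pulls back the counting quasimorphism of \cite[Lemma~7.1]{PS26}, which is nonzero and vanishes on parabolic elements. By homogeneity, $\varrho(\gamma_*)\ne0$ for some class $\gamma_*$ fixing each of the four points.

For each four-point subset $I\subset P$, choose an orientation-preserving homeomorphism $\iota_I:(S^2,I)\to(S^2,I_0)$. For $\beta\in\Gamma$ put
\[
\beta_I=\iota_{\beta(I)}\circ\beta\circ\iota_I^{-1}\in\Mod(S^2,I_0),\qquad
\widehat Q(\beta)=\sum_I\varrho(\beta_I).
\]
Since $(\beta\beta')_I=\beta_{\beta'(I)}\beta'_I$, the function $\widehat Q$ is a quasimorphism. Its homogenization differs from it by a bounded function, and agrees with it on classes fixing $P$ pointwise.

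The square of a half twist is a Dehn twist, and each $\beta_I$ of a Dehn twist is a Dehn twist or trivial. So the homogenization vanishes on half twists. Multiply it by a small positive constant to obtain an admissible $Q$. We define $\psi=\psi_k$ to be the quasimorphism that Proposition~\ref{prop:psi} assigns to this $Q$. It has properties (a) and (b).

\subsection{Braiding in a small disk}

\begin{proof}[Proof of Theorem~\ref{thm:qm}(c)]
Choose a smooth disk $U$ which contains $D_1,D_2,D_3$ in its interior and misses the other $D_j$. Its area is less than $3a+(1-ka)<4a<4/k$. By conjugation invariance it suffices to find $g$ supported in $U$.

A Dehn twist about a curve in $U$ enclosing two of the three disks is realized by a Hamiltonian diffeomorphism: rotate the enclosed disk by a full turn, and cut off the rotation in a thin collar. This map is supported in the collar. Such twists generate the pure mapping class group of the four-punctured sphere. Hence some product $g$ of them fixes every $D_i$ pointwise and represents $\gamma_*$, where the fourth point is any point outside $U$.

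All labels of $g^n$ equal $[g]^n$, where $[g]\in\Gamma$ is the class of $g$. By \eqref{eq:pinch}, $\psi(g)=Q([g])$. If $I$ contains the three points of $P\cap U$, then $[g]_I$ is conjugate to $\gamma_*$. If $I$ contains two of them, then $[g]_I$ preserves a curve separating two pairs. Otherwise $[g]_I$ is trivial. Therefore $\widehat Q([g])=(k-3)\varrho(\gamma_*)\ne0$.
\end{proof}

\subsection{Maps preserving a family of circles}

In the next lemma the conjugating map need not preserve area.

\begin{lemma}\label{lem:leaves}
Let $f\in\G$. Suppose that $hfh^{-1}$ maps every circle of latitude to itself, for some homeomorphism $h$ of $S^2$. Then $\psi(f)=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:pinch} and homogeneity, it suffices to bound $\widehat Q$ on $\bigcup_n\mathcal B(f^n)$. This is a topological statement, so we use $h$ as a coordinate system and speak of latitudes and round disks.

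Cover $T$ by the interiors of finitely many sets $\Pi\subset Y$, each a product of $k$ disjoint closed round disks. Since $\Pi$ is contractible, there is a continuous family of orientation-preserving homeomorphisms $\theta^\Pi_y:(S^2,P)\to(S^2,y)$, $y\in\Pi$. On the compact set $T\cap\Pi$, the class $[\theta_y^{-1}\theta^\Pi_y]$ is locally constant, so it takes finitely many values. It is therefore enough to bound $\widehat Q$ on the classes
\[
\beta=\bigl[(\theta^{\Pi'}_{f^n(y)})^{-1}\circ f^n\circ\theta^\Pi_y\bigr],
\qquad y\in\operatorname{int}\Pi,\quad f^n(y)\in\operatorname{int}\Pi' .
\]
Moving $y$ slightly does not change $\beta$, so we may assume that its points lie on distinct latitudes.

The pairs $(y,c)$, where $y\in\Pi$ and $c$ is a latitude missing $y$, form a semialgebraic set. This set has finitely many components, and the isotopy class of $(\theta_y^\Pi)^{-1}(c)$ in $S^2\setminus P$ is constant on each. As $\Pi$ varies we obtain a finite set $\mathcal S$ of classes of curves.

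Given $I\subset P$, choose a latitude $c$ separating $\theta^\Pi_y(I)$ into two pairs. Since $f^n(c)=c$, the class $\beta$ carries a member of $\mathcal S$ which separates $I$ into two pairs to another member of $\mathcal S$. Thus $\beta_I$ lies in one of finitely many cosets of curve stabilizers in $\Mod(S^2,I_0)$. The quasimorphism $\varrho$ is bounded on each such coset, so $\widehat Q(\beta)$ is bounded.
\end{proof}

\section{Vanishing on flows}\label{sec:flows}

We now prove Theorem~\ref{thm:qm}(d). Fix a nontrivial flow $f^t$. We first split off the motion along periodic orbits, to which Lemma~\ref{lem:leaves} applies. We then show that the rest differs from a uniformly small map by a map whose support has small area.

\subsection{Periodic and nonperiodic orbits}

Every non-fixed point lies in the interior of a \emph{flow box}. This is an embedding $(y,t)\mapsto f^t(y)$ of $J\times[-\tau,\tau]$, where $J$ is a compact arc, called a \emph{transversal} \cite{Whi33,Haj68}. After shortening $J$, a flow box can be extended along any compact embedded orbit segment.

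By invariance, the area in a flow box has the form $m\times dt$. Here $m$ is a finite measure on $J$ which is positive on open intervals. It may have atoms.

Let $\mathcal P$ be the union of the nonconstant periodic orbits, and let $N=S^2\setminus\mathcal P$.

\begin{lemma}\label{lem:orbits}
Let $J$ be a transversal.
\begin{enumerate}
\item[(i)] Every orbit meets $J$ in at most one point.
\item[(ii)] The set $\mathcal P$ is open. Each orbit in it lies in the interior of a closed annulus fibred by periodic orbits.
\item[(iii)] $m(J\cap N)=0$. In particular $\mathcal P$ is nonempty and $J\cap\mathcal P$ is dense in $J$.
\item[(iv)] Every connected component of $N$ meets $J$ in at most one point.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that an orbit meets $J$ successively at two different points. The orbit arc and the subarc of $J$ between them form a Jordan curve. The flow enters one of its two sides through the subarc and never leaves that side. The points just behind the subarc then form an open set which contains no recurrent point. This contradicts Poincar\'e recurrence, and proves (i).

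Points of a transversal near a periodic point return to the transversal, with a continuous return time. By (i) they return to themselves, which proves (ii). Also by (i), a recurrent point which is not fixed is periodic. So $N$ meets a flow box in a null set, which proves (iii).

Between two points of $J\cap N$ there is a periodic point, by (iii). Its orbit is a Jordan curve which crosses $J$ exactly once, so it separates the two points. This proves (iv).
\end{proof}

For a continuous flow-invariant function $\lambda$ on $S^2$, put $f_\lambda(x)=f^{\lambda(x)}(x)$. Then $f_\lambda f_{\lambda'}=f_{\lambda+\lambda'}$, so these maps are commuting homeomorphisms. They preserve area, as one sees by approximating $\lambda$ uniformly by invariant step functions.

Choose a locally finite partition of unity $\lambda^{(1)},\lambda^{(2)},\dots$ on $\mathcal P$ by continuous invariant functions, each supported inside an annulus as in (ii). Extend them by zero, and put
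\[
\lambda_n=1-\sum_{i\le n}\lambda^{(i)} .
\]
These functions take values in $[0,1]$, equal one on $N$, and vanish on any given compact subset of $\mathcal P$ for large $n$. By the Schoenflies theorem, each $f_{\lambda^{(i)}}$ satisfies the hypothesis of Lemma~\ref{lem:leaves}. Hence
\begin{equation}\label{eq:remainder}
\psi(f^1)=\psi(f_{\lambda_n})\qquad\text{for all }n .
\end{equation}

\subsection{Thin boxes around the remaining motion}

Fix $\delta>0$ and a closed round disk $O\subset\mathcal P$ of diameter less than $\delta$. The set
\[
F=\{x:\diam f^{[-6,6]}(x)\ge\delta\}
\]
is compact and contains no fixed point. For a flow box $J\times[-\tau,\tau]$ with $\tau\ge6$, call $J\times[-\tau+4,\tau-4]$ its \emph{core}. Call $J\times[-\tau,-\tau+6]$ and $J\times[\tau-6,\tau]$ its \emph{ends}.

\begin{lemma}\label{lem:boxes}
For every $\alpha>0$ there are finitely many pairwise disjoint flow boxes, disjoint from $O$ and of total area less than $\alpha$, such that:
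\begin{enumerate}
\item[(i)] the interiors of the cores cover $N\cap F$;
\item[(ii)] every end has diameter less than $\delta$;
\item[(iii)] the endpoints of every transversal are periodic and are not atoms of $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z$ be a component of the compact set $N$. It is invariant. Cover $F$ by finitely many flow boxes and apply Lemma~\ref{lem:orbits}(iv). This shows that $Z\cap F$ lies in finitely many compact segments of nonperiodic orbits.

On each of these orbits choose a point $x$, and choose $\tau\ge6$ so large that the orbit meets $F$ only in $f^{(-\tau+4,\tau-4)}(x)$. Since $f^{\pm\tau}(x)\notin F$, the first and last six time units of the segment $f^{[-\tau,\tau]}(x)$ have diameter less than $\delta$. Thicken these segments to disjoint flow boxes which satisfy (ii) and whose transversals have periodic endpoints. The union $W_Z$ of $S^2\setminus F$ and the interiors of their cores is an open neighborhood of $Z$.

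In a compact metric space, a component has arbitrarily small neighborhoods which are both open and closed. So $N$ is a disjoint union of finitely many compact sets $N_j$, each a union of components and each contained in some $W_{Z_j}$. The sets $N_j$ are invariant.

For each box attached to $Z_j$, replace its transversal $J$ by finitely many disjoint closed subarcs whose interiors cover $J\cap N_j$. By Lemma~\ref{lem:orbits}(iii), and because $m$ has only countably many atoms, these subarcs can be chosen to satisfy (iii), to have arbitrarily small total measure, and to lie arbitrarily close to $J\cap N_j$. The new boxes lie arbitrarily close to $N_j$. They therefore miss $O$, and boxes belonging to different $j$ are disjoint. Property (ii) is inherited, and (i) follows from the invariance of $N_j$.
\end{proof}

We will use the Oxtoby--Ulam theorem \cite{OU41} in the following form. \emph{Consider two finite Borel measures on a closed disk, of equal total mass, which vanish on points and on the boundary and are positive on nonempty open sets. Then one is carried to the other by a homeomorphism fixing the boundary pointwise.}

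\begin{lemma}\label{lem:split}
For large $n$ we have $f_{\lambda_n}=uv$, where $u,v\in\G$, the map $u$ is supported in the union of the boxes of Lemma~\ref{lem:boxes}, and $v$ moves every point by at most $2\delta$.
\end{lemma}

\begin{proof}
Take $n$ so large that $\lambda_n$ vanishes at the endpoints of all transversals, and on the part of $F$ outside the interiors of the cores. This is possible because both sets are compact subsets of $\mathcal P$.

Consider one box $J\times[-\tau,\tau]$. Fix a continuous function $\varphi\ge0$ on $J$ which vanishes at the endpoints and has $\int\varphi\,dm=1$. Put
\[
\epsilon_n=\int_J\lambda_n\,dm,\qquad \xi=\lambda_n-\epsilon_n\varphi .
\]
By Lemma~\ref{lem:orbits}(iii), $\epsilon_n\to0$. So for large $n$ we have $\epsilon_n\varphi\le1$ and $|\xi|\le1$. Moreover $\int\xi\,dm=0$, and $\xi$ vanishes at the endpoints of $J$. Define
\[
u(y,t)=(y,t+\xi(y))\qquad\text{for }|t|\le\tau-2 .
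\]
The two remaining pieces $\{t\le-\tau+2\}$ and $\{t\ge\tau-2\}$ of the box have the same areas as
\[
\{t\le-\tau+2+\xi(y)\}\qquad\text{and}\qquad\{t\ge\tau-2+\xi(y)\},
\]
respectively. All four pieces are closed disks whose boundaries have zero area. Extend $u$ over the two pieces by stretching linearly in $t$, and correct the extension by the Oxtoby--Ulam theorem. The result is an area-preserving homeomorphism of the box which fixes its boundary. Do this in every box, and let $u$ be the identity elsewhere. Put $v=u^{-1}f_{\lambda_n}$.

On a core we have $v(y,t)=(y,t+\epsilon_n\varphi(y))$. This moves points by less than $\delta$ when $n$ is large.

Now let $x$ lie in no core, and put $x'=f_{\lambda_n}(x)$. Either $x\notin F$ or $\lambda_n(x)=0$, so $x'$ is within $\delta$ of $x$. If $x'$ lies in no box, then $v(x)=x'$. If $x'=(y,t)$ lies in a box, then $|t|>\tau-5$, since otherwise $x$ would lie in its core. As $|\xi|\le1$, the points $x'$ and $u^{-1}(x')$ then lie in the same end. They are within $\delta$ of each other by Lemma~\ref{lem:boxes}(ii).
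\end{proof}

\subsection{Removing the thin part}\label{sec:end}

\begin{proof}[Completion of the proof of Theorem~\ref{thm:qm}]
Take $\alpha<\min\{\tfrac12\area O,\tfrac14\}$. The boxes of Lemma~\ref{lem:boxes} are disjoint closed topological disks. Enlarge them slightly and join them by thin bands. This gives a smooth closed disk $B$ of area less than $\alpha$ which contains them and misses $O$. Choose a smooth disk $B'\subset O$ of the same area.

There is $s\in\Ham(S^2)$ with $s(B)=B'$ and $\norm{s}_{\rm H}\le2\alpha$. Indeed, after a Hamiltonian conjugation the two disks lie symmetrically in a round disk of area less than $2\alpha$. A half turn of that disk, cut off near its boundary, exchanges them.

Write $f_{\lambda_n}=uv$ as in Lemma~\ref{lem:split}, and put $u'=sus^{-1}$. Then $u'$ is supported in $O$, so $u'v$ moves every point by at most $3\delta$. We have
\[
uv=(usu^{-1})\,s^{-1}\,(u'v).
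\]
By property (a) and conjugation invariance, multiplication by a conjugate of $s^{\pm1}$ changes $\psi$ by at most $k\norm{s}_{\rm H}$. Using \eqref{eq:remainder}, we obtain
\[
|\psi(f^1)|=|\psi(uv)|\le|\psi(u'v)|+4k\alpha .
\]
Since $\psi$ is continuous and $\psi(\id)=0$, the right side is arbitrarily small for small $\delta$ and $\alpha$. Hence $\psi(f^1)=0$.
\end{proof}

\section{Miscellaneous results}\label{sec:misc}

\subsection{On the disk}

\begin{corollary}
Consider the group of homeomorphisms of the closed disk which preserve orientation and area, its subgroup fixing the boundary pointwise, and its subgroup of maps supported in the interior. None of the three is generated by its flows.
\end{corollary}

\begin{proof}
Normalize the area of the disk to one and collapse the boundary to a point. This defines a continuous homomorphism from each of the three groups to $\G$, which sends flows to flows. Its image contains every element supported in a small disk away from the collapsed point. Now apply Theorem~\ref{thm:main}.
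\end{proof}

\subsection{On products of a fixed number of flows}

In the smooth group, flows do generate. The next corollary shows that no fixed number of them suffices, even approximately. For $m=1$ its Hofer estimate is \cite[Theorem~1.4]{PS26}.

\begin{corollary}
There are $g\in\Ham(S^2)$ and $c,C>0$ with the following property. If $\phi$ is a product of $m$ autonomous Hamiltonian diffeomorphisms, then
\[
d_{\rm H}(g^n,\phi)\ge cn-Cm\qquad(n\ge1).
\]
Moreover, if $cn>Cm$, then $g^n$ is not a uniform limit of products of $m$ flows.
\end{corollary}

\begin{proof}
Let $\psi=\psi_6$ have defect $D$, and choose $g$ with $\psi(g)>0$. By (d), $|\psi|\le mD$ on products of $m$ flows. By continuity the same holds on their uniform limits. Put $c=\psi(g)/6$ and $C=D/6$, and use (a).
\end{proof}

\begin{remark}
Our argument is confined to genus zero, because Proposition~\ref{prop:quasi} depends on the algebra in (F5). It also leaves open whether $\G$ is generated by homeomorphisms of finite topological entropy.
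\end{remark}

\begin{thebibliography}{CHMSS22}

\bibitem[Ban78]{Ban78}
A.~Banyaga, \emph{Sur la structure du groupe des diff\'eomorphismes qui pr\'eservent une forme symplectique}, Comment. Math. Helv. \textbf{53} (1978), 174--227.

\bibitem[BC09]{BC09}
P.~Biran and O.~Cornea, \emph{Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. \textbf{13} (2009), 2881--2989.

\bibitem[BC12]{BC12}
P.~Biran and O.~Cornea, \emph{Lagrangian topology and enumerative geometry}, Geom. Topol. \textbf{16} (2012), 963--1052.

\bibitem[BK13]{BK13}
M.~Brandenbursky and J.~K\k{e}dra, \emph{On the autonomous metric on the group of area-preserving diffeomorphisms of the 2-disc}, Algebr. Geom. Topol. \textbf{13} (2013), 795--816.

\bibitem[BM19]{BM19}
M.~Brandenbursky and M.~Marcinkowski, \emph{Entropy and quasimorphisms}, J. Mod. Dyn. \textbf{15} (2019), 143--163.

\bibitem[Cho05]{Cho05}
C.-H.~Cho, \emph{Products of Floer cohomology of torus fibers in toric Fano manifolds}, Comm. Math. Phys. \textbf{260} (2005), 613--640.

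\bibitem[CHMSS22]{CHMSS22}
D.~Cristofaro-Gardiner, V.~Humili\`ere, C.~Y.~Mak, S.~Seyfaddini and I.~Smith, \emph{Quantitative Heegaard Floer cohomology and the Calabi invariant}, Forum Math. Pi \textbf{10} (2022), e27. Numbering as in arXiv:2105.11026v2.

\bibitem[CHS24a]{CHS24a}
D.~Cristofaro-Gardiner, V.~Humili\`ere and S.~Seyfaddini, \emph{Proof of the simplicity conjecture}, Ann. of Math. \textbf{199} (2024), 181--257.

\bibitem[CHS24b]{CHS24b}
D.~Cristofaro-Gardiner, V.~Humili\`ere and S.~Seyfaddini, \emph{PFH spectral invariants on the two-sphere and the large scale geometry of Hofer's metric}, J. Eur. Math. Soc. \textbf{26} (2024).

\bibitem[EP03]{EP03}
M.~Entov and L.~Polterovich, \emph{Calabi quasimorphism and quantum homology}, Int. Math. Res. Not. (2003), 1635--1676.

\bibitem[EPP12]{EPP12}
M.~Entov, L.~Polterovich and P.~Py, \emph{On continuity of quasimorphisms for symplectic maps}, in \emph{Perspectives in analysis, geometry, and topology}, Progr. Math. \textbf{296}, Birkh\"auser, 2012, 169--197.

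\bibitem[Fat80]{Fat80}
A.~Fathi, \emph{Structure of the group of homeomorphisms preserving a good measure on a compact manifold}, Ann. Sci. \'Ecole Norm. Sup. \textbf{13} (1980), 45--93.

\bibitem[GG04]{GG04}
J.-M.~Gambaudo and \'E.~Ghys, \emph{Commutators and diffeomorphisms of surfaces}, Ergodic Theory Dynam. Systems \textbf{24} (2004), 1591--1617.

\bibitem[H\'aj68]{Haj68}
O.~H\'ajek, \emph{Dynamical systems in the plane}, Academic Press, 1968.

\bibitem[JW25]{JW25}
Y.~Jia and R.~Webb, \emph{Balanced curves, quasimorphisms, and the equator conjecture}, arXiv:2511.22698.

\bibitem[KS21]{KS21}
A.~Kislev and E.~Shelukhin, \emph{Bounds on spectral norms and barcodes}, Geom. Topol. \textbf{25} (2021), 3257--3350.

\bibitem[LZ18]{LZ18}
R.~Leclercq and F.~Zapolsky, \emph{Spectral invariants for monotone Lagrangians}, J. Topol. Anal. \textbf{10} (2018), 627--700.

\bibitem[Oh06]{Oh06}
Y.-G.~Oh, \emph{$C^0$-coerciveness of Moser's problem and smoothing area preserving homeomorphisms}, preprint, 2006.

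\bibitem[OU41]{OU41}
J.~C.~Oxtoby and S.~M.~Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. \textbf{42} (1941), 874--920.

\bibitem[PS23]{PS23}
L.~Polterovich and E.~Shelukhin, \emph{Lagrangian configurations and Hamiltonian maps}, Compos. Math. \textbf{159} (2023), 2483--2520.

\bibitem[PS26]{PS26}
L.~Polterovich and E.~Shelukhin, \emph{The space of equators has infinite Hofer's diameter}, arXiv:2610.31940.

\bibitem[Sik90]{Sik90}
J.-C.~Sikorav, \emph{Syst\`emes hamiltoniens et topologie symplectique}, ETS Editrice, Pisa, 1990.

\bibitem[Sik07]{Sik07}
J.-C.~Sikorav, \emph{Approximation of a volume-preserving homeomorphism by a volume-preserving diffeomorphism}, preprint, 2007.

\bibitem[Whi33]{Whi33}
H.~Whitney, \emph{Regular families of curves}, Ann. of Math. \textbf{34} (1933), 244--270.

\end{thebibliography}
\end{document}
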